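\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\ind}{\mathbb{I}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Mimicking by a Markov process]{Mimicking an It\^o process by a Markov
solution of a stochastic differential equation}
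\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brunick and Shreve proved that the fixed-time distributions of an It\^o process
with integrable coefficients, and of functionals such as its running maximum,
are matched by a weak solution of a stochastic differential equation. We prove
that this solution can always be chosen to be a Markov process. No hypothesis
is added; in particular, the equation may be degenerate and may have many
solutions. The same is true for It\^o semimartingales with jumps. The proof
rests on a selection theorem: nonempty weakly compact sets of Hilbert space
contractions that are closed under composition contain a solution of the
Chapman--Kolmogorov equations. This theorem also yields a Markov superposition
principle for Fokker--Planck equations and extends Kellerer's theorem on Markov
martingales with given marginals to every dimension.
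\end{abstract}

\maketitle

\section{Introduction}\label{S1}

We show that every It\^o process with integrable drift and covariance is
mimicked by a Markov process that solves a stochastic differential equation
(SDE). In finance, mimicking is used to replace a complicated model of an asset
price by one that gives the same option prices and in which only the current
state matters. The procedure is commonly called Markovian projection. However,
an SDE whose coefficients depend only on time and state can have solutions that
remember their past, and the general mimicking theorems do not say whether this
memory can be avoided.

The subject begins with Krylov \cite{Kry} and Gy\"ongy \cite{G}, who treated
bounded coefficients and uniformly positive definite covariance. Brunick and
Shreve \cite{BS} replaced these conditions by integrability, and they matched
the fixed-time distributions of a large class of path functionals as well.
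Larsson and Long \cite{LL} extended that theorem to It\^o semimartingales with
jumps. Both \cite{BS} and \cite{LL} point out that their mimicking process is
not known to be Markov in general. It is Markov when the mimicking equation is
well posed; see \cite[Corollary 3.13]{BS} and Bentata and Cont \cite{BC}. But
well-posedness is a condition on certain conditional expectations, and these
are rarely known well enough to check it.

The same issue arises for the superposition principle, which represents a
solution of a Fokker--Planck equation as the marginals of a solution of a
martingale problem; see Figalli \cite{F}, Trevisan \cite{Tr} and Bogachev,
R\"ockner and Shaposhnikov \cite{BRS}. Beznea, C\^{\i}mpean and R\"ockner
\cite{BCR} study the Markov property of this representation under a restricted
uniqueness hypothesis. For the continuity equation, Markov representations were
found by Boubel and Juillet \cite{BJ} in dimension one, and by Pitcho \cite{Pi}
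for divergence-free fields that have $BV$ regularity away from a closed
countable set of times. Krylov's Markov selection (see \cite[Chapter 12]{SV})
requires no uniqueness, but it does not preserve a prescribed family of
marginals.

Here we obtain the Markov property, at every time, under exactly the hypotheses
of \cite{BS}, of \cite{LL} and of \cite{BRS}. The Markov property is meant in
the classical sense that past and future are conditionally independent given
the present. The filtration is not made right-continuous, and a simple example
shows that it cannot be. In particular, the strong Markov property in its usual
form is out of reach under these hypotheses.

Our method also applies to a second line of work. Kellerer \cite{Ke} proved
that distributions on $\R$ that increase in convex order are the marginals of a
Markov martingale. His proof selects a solution of the Chapman--Kolmogorov
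equations from compact sets of Lipschitz kernels, on which composition is
continuous. Such kernels are not available in $\R^d$ for $d\ge2$, and the
extension to $\R^d$ is listed as an open question in \cite{BJ}. Hirsch and
Roynette \cite{HR} constructed a martingale in $\R^d$ without the Markov
property. Pammer, Robinson and Schachermayer \cite{PRS} constructed a strong
Markov martingale after Gaussian regularization of the marginals. We prove
Kellerer's statement in every dimension, without regularization. The
counterexample in $\R^4$ given in \cite{PRS} is consistent with this, because
filtrations there are enlarged to satisfy the usual conditions.

Section \ref{S2} explains the obstacle by means of an example, and Section
\ref{S3} states the results. Section \ref{S4} is the core of the paper. It
proves that Kellerer's selection can be made without any joint continuity of
composition. Two classical devices enter the proof. One is passage to a minimal
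compact set closed under a separately continuous product, as in the
Ellis--Numakura lemma on idempotents \cite{El}. The other is the use of Baire
category to find points at which weak convergence implies norm convergence, as
in Namioka \cite{Na}. Section \ref{S5} transfers the selection theorem to
measures on path space. Section \ref{S6} contains the closure and tightness
estimates, which follow the pattern of \cite{BS}, and Section \ref{S7}
completes the proofs.

\section{Guiding example}\label{S2}

Let $\zeta=\pm1$ with equal probabilities and set $X_t=\zeta(t-1)$. This
process solves its own mimicking equation $dX_t=X_t(t-1)^{-1}dt$. It is not
Markov, since $X_1=0$ while the past determines the future. The remedy is to
draw a new sign at time $1$. In general, if we resample the future of a
solution at time $t$, conditionally on the state at time $t$, we obtain another
solution with the same marginals. Thus the Markov property can be enforced at
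any finite set of times.

One would like to refine the finite set and pass to a limit, but the Markov
property does not survive weak limits, even when the marginals are fixed. Let
$U$ be uniform on $[0,1]$ and let $r_n$ be the $n$th Rademacher function. The
three-step process
\[
(X^n_0,X^n_1,X^n_2)=\bigl(r_n(U),U,r_n(U)\bigr)
\]
is Markov. It converges in law to $(\zeta,U,\zeta)$, with $\zeta$ independent
of $U$, which is not. In terms of transition operators,
$T^n_{0,2}=T^n_{0,1}T^n_{1,2}$ for every $n$, but the identity fails for the
weak limits. The reason is that for $g(x)=x$ the functions $T^n_{1,2}g=r_n$
have norm one in $L^2$ and converge weakly to zero.

Such a loss of norm is the only obstruction, because in a Hilbert space weak
convergence together with convergence of norms gives strong convergence. Our
task is to prevent the loss at uncountably many times at once. We first shrink
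the sets of admissible transition operators until they are minimal. It then
turns out that, for $t$ just below $u$, all admissible operators for the
interval $[t,u]$ give nearly the same norm to a given vector. We cover the time
axis by countably many intervals on which this happens, and we use Baire
category to prevent the loss at their endpoints.

\section{Main result}\label{S3}

Throughout, $\sE$ is a Polish space. We write $C^\sE$ for the continuous paths
$[0,\infty)\to\sE$, with locally uniform convergence, and $C^d_0$ for the
continuous $\R^d$-valued paths that start at zero. The corresponding spaces of
c\`adl\`ag paths, with the Skorokhod $J_1$ topology, are $D^\sE$ and $D^d_0$.
The pair $(\W,\W^\sE)$ stands for either $(C^d_0,C^\sE)$ or $(D^d_0,D^\sE)$.
For $x\in\W$ we put $x^t=x(\cdot\wedge t)$ and $\Delta(x,t)=x(t+\cdot)-x(t)$.

\begin{definition}[\cite{BS,LL}]\label{Dupd}
A map $\Phi\colon\sE\times\W\to\W^\sE$ is an \emph{updating function} if, for
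all $e\in\sE$, $x\in\W$ and $s,t\ge0$,
\begin{equation}\label{upd}
\Phi_0(e,x)=e,\qquad \Phi_t(e,x)=\Phi_t(e,x^t),\qquad
\Phi_{t+s}(e,x)=\Phi_s\bigl(\Phi_t(e,x),\Delta(x,t)\bigr).
\end{equation}
\end{definition}

\begin{theorem}[Main result]\label{Tmain}
On a filtered probability space, let $W$ be an $r$-dimensional Brownian motion
and let $b$ and $\sigma$ be measurable adapted processes, with values in $\R^d$
and $\R^{d\times r}$, such that
$\E\int_0^t(|b_s|+\|\sigma_s\sigma_s^{tr}\|)\,ds<\infty$ for all $t$. Put
\[
Y_t=\int_0^tb_s\,ds+\int_0^t\sigma_s\,dW_s,\qquad Z=\Phi(Z_0,Y),
\]
where $\Phi\colon\sE\times C^d_0\to C^\sE$ is a continuous updating function
and $Z_0$ is an $\sE$-valued random variable measurable at time zero. Let
$\wh b$ and $\wh\sigma$ be measurable functions on $[0,\infty)\times\sE$, with
values in $\R^d$ and $\R^{d\times d}$, such that for almost every $t$,
\begin{equation}\label{GD}
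\wh b(t,Z_t)=\E[b_t\mid Z_t],\qquad
\wh\sigma\wh\sigma^{tr}(t,Z_t)=\E[\sigma_t\sigma_t^{tr}\mid Z_t]\qquad
\text{a.s.}
\end{equation}
Then there is a filtered probability space
$(\wh\Omega,\wh\sF,\{\wh\sF_t\},\wh{\mathbb P})$, carrying a $d$-dimensional
Brownian motion $\wh W$ and continuous adapted processes $\wh Y$ and $\wh Z$,
with the following properties.
\begin{enumerate}
\item[(i)] $\wh Z=\Phi(\wh Z_0,\wh Y)$ and
$\wh Y_t=\int_0^t\wh b(s,\wh Z_s)\,ds+\int_0^t\wh\sigma(s,\wh Z_s)\,d\wh W_s$
for all $t\ge0$.
\item[(ii)] For every $t\ge0$, $\wh Z_t$ and $Z_t$ have the same law.
\item[(iii)] For every $t\ge0$ and every bounded measurable function $F$,
\begin{equation}\label{Markov}
\wh\E\bigl[F\bigl(\wh Z_{t+\cdot},\Delta(\wh Y,t)\bigr)\bigm|\wh\sF_t\bigr]
=\wh\E\bigl[F\bigl(\wh Z_{t+\cdot},\Delta(\wh Y,t)\bigr)\bigm|\wh Z_t\bigr]
\qquad\text{a.s.}
\end{equation}
In particular, $\wh Z$ and $(\wh Z,\wh Y)$ are Markov processes.
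\end{enumerate}
\end{theorem}

The existence of functions satisfying \eqref{GD}, and of processes satisfying
(i) and (ii), is Theorem 3.6 of \cite{BS}, which we use. The new assertion is
(iii). The updating functions in Examples 3.2--3.4 of \cite{BS} give the
following special cases.

\begin{corollary}[Process, integral and maximum]
Let $X=X_0+Y$, with $Y$ as in Theorem \ref{Tmain} and $X_0$ measurable at time
zero. Let $Z$ be $X$ or, if $d=1$, one of the pairs
$(X_t,\int_0^tX_s\,ds)$ and $(X_t,\max_{s\le t}X_s)$. Then the equation
$d\wh X_t=\wh b(t,\wh Z_t)\,dt+\wh\sigma(t,\wh Z_t)\,d\wh W_t$, in which
$\wh Z$ is the same functional of $\wh X$, has a weak solution for which
$\wh Z$ is a Markov process with the same one-dimensional marginals as $Z$.
\end{corollary}

We turn to processes with jumps. Characteristics are taken with respect to the
truncation function $h(y)=y\ind_{\{|y|\le1\}}$. A semimartingale has
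\emph{differential characteristics} $(b,c,\kappa)$ if its characteristics are
$(\int b_s\,ds,\int c_s\,ds,\kappa_s(dy)\,ds)$. For a vector $b$, a positive
semidefinite matrix $c$ and a L\'evy measure $\kappa$, put
\[
\ell(b,c,\kappa)=|b|+\tr c+\int(1\wedge|y|^2)\,\kappa(dy).
\]

\begin{theorem}[Jumps]\label{Tjump}
On a space with a right-continuous filtration, let $Y$ be an $\R^d$-valued
semimartingale with $Y_0=0$ and predictable differential characteristics
$(b,c,\kappa)$ such that $\E\int_0^t\ell(b_s,c_s,\kappa_s)\,ds<\infty$ for all
$t$. Let $Z=\Phi(Z_0,Y)$, where $\Phi\colon\sE\times D^d_0\to D^\sE$ is a
continuous updating function and $Z_0$ is measurable at time zero. Let
$(\wh b,\wh c,\wh\kappa)$ be a measurable triplet on $[0,\infty)\times\sE$ such
that, for almost every $t$ and every Borel set $A$,
\begin{gather*}
\wh b(t,Z_t)=\E[b_t\mid Z_t],\qquad \wh c(t,Z_t)=\E[c_t\mid Z_t],\\
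\int_A(1\wedge|y|^2)\,\wh\kappa(t,Z_t,dy)
=\E\Bigl[\int_A(1\wedge|y|^2)\,\kappa_t(dy)\Bigm|Z_t\Bigr].
\end{gather*}
Then some filtered probability space carries adapted processes $\wh Y$ and
$\wh Z=\Phi(\wh Z_0,\wh Y)$ such that $\wh Y$ is a semimartingale with
differential characteristics $(\wh b,\wh c,\wh\kappa)(t,\wh Z_t)$ and
conclusions {\rm(ii)} and {\rm(iii)} of Theorem \ref{Tmain} hold.
\end{theorem}

The existence of the triplet, and the theorem without (iii), form the main
result of \cite{LL}. Here and below, semimartingale notions refer to the usual
augmentation of a filtration, whereas \eqref{Markov} refers to the filtration
itself.

In the next two theorems only the marginals are given. A process $X$ is called
Markov if it is Markov for the filtration $\sigma(X_s:s\le t)$.

\begin{theorem}[Markov superposition]\label{Tsup}
Let $b$ and $c$ be Borel functions on $[0,1]\times\R^d$, with values in $\R^d$
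and in the positive semidefinite matrices, and put
$L_tf=b(t,\cdot)\cdot\nabla f+\frac12\tr(c(t,\cdot)\nabla^2f)$. Let
$(\mu_t)_{0\le t\le1}$ be a weakly continuous family of probability measures on
$\R^d$. Assume that $b$ and $c$ are $\mu_t(dz)\,dt$-integrable on bounded sets,
that
\begin{equation}\label{BRS}
\int_0^1\!\!\int\frac{\|c(t,z)\|+|b(t,z)\cdot z|}{(1+|z|)^2}\,\mu_t(dz)\,dt
<\infty,
\end{equation}
and that $\int f\,d\mu_t=\int f\,d\mu_0+\int_0^t\int L_sf\,d\mu_s\,ds$ for all
$t$ and all $f\in C_c^\infty(\R^d)$. Then there is a continuous Markov process
$X$ with marginals $\mu_t$ such that $f(X_t)-\int_0^tL_sf(X_s)\,ds$ is a
martingale for every $f\in C_c^\infty(\R^d)$.
\end{theorem}

Without the word ``Markov,'' this is Theorem 1.1 of \cite{BRS}. The case $c=0$
gives a Markov representation of solutions of the continuity equation in every
dimension.

\begin{theorem}[Kellerer's theorem in $\R^d$]\label{TKel}
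Let $(\mu_t)_{t\ge0}$ be probability measures on $\R^d$ with finite first
moments such that $t\mapsto\int\varphi\,d\mu_t$ is nondecreasing for every
convex $\varphi\colon\R^d\to\R$. Then there is a Markov martingale with
marginals $\mu_t$. If $t\mapsto\mu_t$ is weakly right-continuous, the
martingale can be taken to be c\`adl\`ag.
\end{theorem}

Two examples mark the limits of Theorem \ref{Tmain}. In both, $\zeta=\pm1$ with
equal probabilities and $Y_t=\zeta t$, so that $b$ is bounded and $\sigma=0$.

\begin{example}[No strong Markov solution]
Take $Z=Y$. A continuous process $\wh Z$ with the marginals of $Z$ satisfies
$|\wh Z_t|=t$ for all $t$, so $\wh Z_t=\wh\zeta t$ for a symmetric sign
$\wh\zeta$. This sign is $\wh\sF_{0+}$-measurable, while $\wh Z_0=0$. Hence no
mimicking process satisfies \eqref{Markov} with $\wh\sF_{t+}$ in place of
$\wh\sF_t$, and none is strong Markov for a right-continuous filtration.
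\end{example}

\begin{example}[Continuity of $\Phi$ is needed]
On $\sE=\R^2$ consider the Borel updating function
\[
\Phi_t(e_1,e_2;x)=\Bigl(e_1+x(t),\ e_2+\int_0^t
\ind_{\{x'(s)\text{ exists and }|x'(s)|=1\}}\,ds\Bigr).
\]
Let $Z_0=(G,0)$, with $G$ standard normal and independent of $\zeta$. Then
$Z_t=(G+\zeta t,t)$, and \eqref{GD} holds with $\wh b(t,z)=\tanh(tz_1)$ and
$\wh\sigma=0$. Since $|\wh b|<1$, the second component of $\wh Z$ is constant
for every solution of (i). Thus (i) and (ii) cannot both hold.
\end{example}

Our proof uses Zorn's lemma, and we make no claim that the Markov solution is
unique. We also leave open whether \eqref{Markov} can be arranged at all
stopping times of the unaugmented filtration.

\section{Selection of transition operators}\label{S4}

Let $(H_t)_{t\ge0}$ be separable Hilbert spaces, all real or all complex. For
operators, ``weak'' and ``strong'' refer to the weak and strong operator
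topologies, and topological terms refer to the weak one unless we say
otherwise. We use the following standard facts about linear contractions. The
contractions from $H_t$ to $H_s$ form a compact metrizable space, on which
$A\mapsto\|Ag\|$ is lower semicontinuous for each $g\in H_t$. Composition is
weakly continuous in each factor separately. If $B_n\to B$ strongly and
$A_n\to A$ weakly (or strongly), then $A_nB_n\to AB$ weakly (or strongly).

\begin{definition}
A \emph{system} is a family $(K_{s,t})_{s<t}$ in which $K_{s,t}$ is a nonempty
closed set of contractions from $H_t$ to $H_s$ and
\[
K_{s,t}K_{t,u}\subset K_{s,u},\qquad s<t<u.
\]
A \emph{chain} on a set $F$ of times is a choice of $T_{s,t}\in K_{s,t}$, for
$s<t$ in $F$, such that $T_{s,t}T_{t,u}=T_{s,u}$ for $s<t<u$ in $F$. We let
$T_{t,t}$ be the identity.
\end{definition}

\begin{theorem}[Selection]\label{Tsel}
Every system has a chain on $[0,\infty)$.
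\end{theorem}

The proof occupies the rest of this section. If $\max F_1=\min F_2=t$, chains
on $F_1$ and $F_2$ can be \emph{joined} to form a chain on $F_1\cup F_2$ by
setting $T_{s,u}=T_{s,t}T_{t,u}$ for $s<t<u$. It therefore suffices to find a
chain on each interval $[n,n+1]$, and we restrict all times to $[0,1]$.

\subsection{Minimal systems}

Order systems by inclusion of all their members. By compactness, the
intersection of a totally ordered family of systems is a system. Zorn's lemma
shows that the given system contains a minimal one. \emph{For the rest of this
section we assume that $(K_{s,t})_{0\le s<t\le1}$ is minimal.}

For $t<u$ and $g\in H_u$ define
\[
\osc_{t,u}(g)=\sup_{A\in K_{t,u}}\|Ag\|-\inf_{A\in K_{t,u}}\|Ag\|.
\]
Clearly
\begin{equation}\label{Lip}
|\osc_{t,u}(g)-\osc_{t,u}(g')|\le2\|g-g'\|.
\end{equation}
Call $A\in K_{s,t}$ \emph{regular} if every sequence in $K_{s,t}$ that
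converges weakly to $A$ converges strongly to $A$.

\begin{lemma}\label{Lmin}
The following hold.
\begin{enumerate}
\item[(a)] For $s<t<u$, the set $K_{s,t}K_{t,u}$ is dense in $K_{s,u}$.
\item[(b)] For $u>0$ and $g\in H_u$, we have
$\lim_{t\uparrow u}\osc_{t,u}(g)=0$.
\item[(c)] Every $K_{s,t}$ contains a regular operator.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix $t$. Let $K'_{s,u}$ be the closure of $K_{s,t}K_{t,u}$ if $s<t<u$, and
let $K'_{s,u}=K_{s,u}$ otherwise. If $s<v<t<u$, separate continuity gives
\[
K_{s,v}K'_{v,u}\subset\overline{K_{s,v}K_{v,t}K_{t,u}}\subset K'_{s,u}.
\]
The case $s<t<v<u$ is symmetric, and in the other cases the inclusion
$K'_{s,v}K'_{v,u}\subset K'_{s,u}$ is immediate. So $K'$ is a system, and
$K'=K$ by minimality.

(b) For $t<u$ let $m(t)=\min_{A\in K_{t,u}}\|Ag\|$. The minimum is attained by
lower semicontinuity. Since $K_{s,t}K_{t,u}\subset K_{s,u}$ and all operators
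are contractions, $m$ is nondecreasing. Let $m^*=\lim_{t\uparrow u}m(t)$. For
each $t<u$, replace $K_{t,u}$ by the nonempty closed set
$\{A\in K_{t,u}:\|Ag\|\le m^*\}$, and leave the other sets unchanged. The
inequality $\|Ag\|\le m^*$ is preserved when $A$ is multiplied on the left by a
contraction, so the result is a system. By minimality it equals $K$. Hence
$\osc_{t,u}(g)\le m^*-m(t)$, which tends to zero.

(c) Let $(g_k)$ be dense in $H_t$. A bounded lower semicontinuous function on a
compact metric space is continuous at the points of a dense $G_\delta$ set. By
Baire's theorem, the functions $A\mapsto\|Ag_k\|$ on $K_{s,t}$ have a common
point of continuity $A$. If $A_n\to A$ weakly in $K_{s,t}$, then
$A_ng_k\to Ag_k$ weakly and the norms converge. Thus $A_ng_k\to Ag_k$ in norm
for every $k$, and $A_n\to A$ strongly.
\end{proof}

\begin{lemma}\label{Llim}
Let $T$ be a chain on $F$, and suppose that $t=\inf F\notin F$. Let $t_n\in F$
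decrease to $t$ and let $R_n\in K_{t,t_n}$. Along a subsequence, the weak
limits
\[
T_{t,u}=\lim_nR_nT_{t_n,u},\qquad u\in F,
\]
all exist, and they extend $T$ to a chain on $F\cup\{t\}$.
\end{lemma}

\begin{proof}
For large $n$ the operator $R_nT_{t_n,u}$ lies in $K_{t,u}$. A diagonal
argument gives a subsequence along which the limit exists for each $u=t_k$. If
the limit exists for $u$, and $v\in F$ with $v>u$, then by separate continuity
it exists for $v$ and equals $T_{t,u}T_{u,v}$. This proves both assertions.
\end{proof}

\subsection{Ladders}

Lemma \ref{Lmin}(b) allows us to step backward in time with small oscillation,
but it gives no lower bound on the size of the step. We therefore work with
transfinite partitions.

\begin{definition}
Let $s<u$. A \emph{ladder} on $[s,u]$ is a chain $T$ on a closed set
$F\subset[s,u]$ containing $s$ and $u$ such that:
\begin{enumerate}
\item[(a)] $F$ contains no strictly increasing infinite sequence;
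\item[(b)] $T_{a,b}$ is regular for every \emph{gap} $(a,b)$, that is, for
every connected component of $[s,u]\setminus F$.
\end{enumerate}
Given a finite set $G\subset H_u$ and $\eps>0$, the ladder is
\emph{$(G,\eps)$-fine} if every gap $(a,b)$ satisfies $b-a\le\eps$ and
\begin{equation}\label{fine}
\osc_{t,b}(T_{b,u}g)\le\eps,\qquad t\in(a,b),\ g\in G.
\end{equation}
\end{definition}

By (a), $F$ is well ordered when read from right to left. Each point of $F$
other than $s$ is the right endpoint of a gap, so $F$ is countable. Each point
other than $u$ is either the left endpoint of a gap or the limit of a strictly
decreasing sequence in $F$.

\begin{proposition}[Density]\label{Pdense}
Let $L_{s,u}(G,\eps)$ be the set of operators $T_{s,u}$, where $T$ ranges over
the $(G,\eps)$-fine ladders on $[s,u]$. Then $L_{s,u}(G,\eps)$ is dense in
$K_{s,u}$.
\end{proposition}

\begin{proof}
We first show that this set is nonempty. By transfinite recursion we construct
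strictly decreasing times $t_\alpha\in[s,u]$, starting from $t_0=u$, and a
chain on them. If $b=t_\alpha>s$, Lemma \ref{Lmin}(b), applied to the finitely
many vectors $T_{b,u}g$, gives $a\in[s,b)$ such that $b-a\le\eps$ and
\eqref{fine} holds. Put $t_{\alpha+1}=a$, choose a regular $T_{a,b}\in K_{a,b}$
and join it to the chain. At a countable limit ordinal $\lambda$, put
$t_\lambda=\inf_{\alpha<\lambda}t_\alpha$ and extend the chain by Lemma
\ref{Llim}, with any choice of the $R_n$. The intervals
$(t_{\alpha+1},t_\alpha)$ are disjoint, so the recursion reaches $s$ at a
countable ordinal. The times form a closed set whose gaps are these intervals,
and we have a $(G,\eps)$-fine ladder.

The sets $L_{s,u}(G,\eps)$ shrink as $G$ grows and $\eps$ decreases. By
compactness,
\[
L_{s,u}=\bigcap_{G,\eps}\overline{L_{s,u}(G,\eps)}
\]
is a nonempty closed subset of $K_{s,u}$. We claim that $(L_{s,u})$ is a
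system. Let $A\in L_{s,t}$ and $B\in L_{t,u}$, and fix $G\subset H_u$ and
$\eps$. If $B'\in L_{t,u}(G,\eps)$ and $A'\in L_{s,t}(B'G,\eps)$, joining the
two ladders shows that $A'B'\in L_{s,u}(G,\eps)$. Keeping $B'$ fixed, let $A'$
tend to $A$. This gives $AB'\in\overline{L_{s,u}(G,\eps)}$. Now let $B'$ tend
to $B$. This gives $AB\in\overline{L_{s,u}(G,\eps)}$, which proves the claim.
By minimality, $L_{s,u}=K_{s,u}$.
\end{proof}

Because the operator across a gap is regular, the weak approximation provided
by Proposition \ref{Pdense} is a strong approximation there. This lets us
refine a ladder while hardly changing it.

\begin{proposition}[Refinement]\label{Pref}
Let $T$ be a ladder on $[0,1]$ with time set $F$. Let $\Gamma$ be a finite set
of pairs $(q,g)$ with $q\in F$ and $g\in H_q$, and let $\eps>0$. There is a
ladder $T'$ on $[0,1]$, with time set $F'\supset F$ and gaps of length at most
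$\eps$, such that for every $(q,g)\in\Gamma$,
\begin{align}
\|T'_{t,q}g-T_{t,q}g\|&\le\eps(q-t)
&&\text{if }t\in F,\ t\le q,\label{ref1}\\
\osc_{t,b'}(T'_{b',q}g)&\le\eps
&&\text{if $(a',b')$ is a gap of $F'$ and }a'<t<b'\le q.\label{ref2}
\end{align}
\end{proposition}

\begin{proof}
We construct $F'\cap[t,1]$ and the chain $T'$ on it by transfinite recursion
over $t\in F$, from right to left, checking \eqref{ref1} as we go. At $t=1$
there is nothing to do.

Suppose that the construction has reached $b$ and that $(a,b)$ is a gap of $F$.
Put
\[
G=\{T'_{b,q}g:(q,g)\in\Gamma,\ q\ge b\}.
\]
Since $T_{a,b}$ is regular, Proposition \ref{Pdense} gives a $(G,\eps)$-fine
ladder $S$ on $[a,b]$ such that $\|(S_{a,b}-T_{a,b})f\|\le\eps(b-a)$ for all
$f\in G$. Join $S$ to $T'$. The new gaps have length at most $\eps$ and satisfy
\eqref{ref2}. For $(q,g)\in\Gamma$ with $q\ge b$,
\[
\|T'_{a,q}g-T_{a,q}g\|
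\le\|(S_{a,b}-T_{a,b})T'_{b,q}g\|+\|T_{a,b}(T'_{b,q}g-T_{b,q}g)\|
\le\eps(b-a)+\eps(q-b).
\]
This is \eqref{ref1} at $a$.

Suppose next that $t\in F$ is the limit of a strictly decreasing sequence
$t_n\in F$, and that the construction has reached every point of $F$ above $t$.
Extend $T'$ to $t$ by Lemma \ref{Llim}, taking $R_n=T_{t,t_n}$. For
$(q,g)\in\Gamma$ with $q>t$, the vector $T'_{t,q}g-T_{t,q}g$ is the weak limit
of a subsequence of
\[
T_{t,t_n}\bigl(T'_{t_n,q}g-T_{t_n,q}g\bigr).
\]
These vectors have norm at most $\eps(q-t)$, so \eqref{ref1} holds at $t$.

The complement of the resulting set $F'$ is the union of the gaps of the
inserted ladders. Hence $F'$ is closed, and $T'$ is regular across each of its
gaps. A strictly increasing sequence in $F'$ would eventually lie in a single
gap of $F$, and therefore in the time set of a single inserted ladder, which is
impossible. Thus $T'$ is a ladder.
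\end{proof}

\subsection{Passage to all times}

\begin{proof}[Proof of Theorem \ref{Tsel}]
\emph{Step 1: A chain on a dense set.}
Fix a countable dense set $H_q^0\subset H_q$ for each $q$. Let $T^0$ be any
ladder on $[0,1]$, with time set $F_0$. Given $T^n$ and $F_n$, list the
countably many pairs $(q,g)$ with $q\in F_n$ and $g\in H^0_q$. Let $\Gamma_n$
consist of the first $n$ entries from each of the lists made at stages
$0,\dots,n$. Obtain $T^{n+1}$ and $F_{n+1}$ from Proposition \ref{Pref}, with
$\Gamma=\Gamma_n$ and $\eps=2^{-n}$.

The set $F_\infty=\bigcup_nF_n$ is countable and dense, and it contains $0$ and
$1$. The sets $\Gamma_n$ increase, and every pair $(q,g)$ with $q\in F_\infty$
and $g\in H_q^0$ belongs to one of them. By \eqref{ref1}, the strong limit
$T_{s,q}=\lim_nT^n_{s,q}$ exists for all $s<q$ in $F_\infty$. Strong limits
respect products, so $T$ is a chain on $F_\infty$.

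We claim that for $t\notin F_\infty$, $q\in F_\infty\cap(t,1]$ and $g\in H_q$,
\begin{equation}\label{thin}
\inf\bigl\{\osc_{t,b}(T_{b,q}g):b\in F_\infty,\ t<b\le q\bigr\}=0.
\end{equation}
By \eqref{Lip} we may assume that $g\in H^0_q$. Let $n$ be so large that
$(q,g)\in\Gamma_n$, and let $(a,b)$ be the gap of $F_{n+1}$ that contains $t$.
Then $b\le q$, and \eqref{ref2} gives $\osc_{t,b}(T^{n+1}_{b,q}g)\le2^{-n}$. By
\eqref{ref1},
\[
\|T_{b,q}g-T^{n+1}_{b,q}g\|\le\sum_{m>n}2^{-m}=2^{-n}.
\]
Hence $\osc_{t,b}(T_{b,q}g)\le3\cdot2^{-n}$, and \eqref{thin} follows.

\smallskip
\emph{Step 2: Insertion of one time.}
Fix $t\notin F_\infty$, and choose $p_k\uparrow t$ and $q_k\downarrow t$ in
$F_\infty$. Fix a metric for the weak topology on each $K_{p_j,q_j}$. By Lemma
\ref{Lmin}(a) and separate continuity, there are $A_k\in K_{p_k,t}$ and
$B_k\in K_{t,q_k}$ such that $T_{p_j,p_k}A_kB_kT_{q_k,q_j}$ is within $1/k$ of
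$T_{p_j,q_j}$ for every $j\le k$. It follows that
\begin{equation}\label{prod}
(T_{p,p_k}A_k)(B_kT_{q_k,q})\to T_{p,q}\quad\text{weakly},\qquad
p<t<q,\quad p,q\in F_\infty.
\end{equation}
After passing to a subsequence, we may define the weak limits
\[
T_{p,t}=\lim_kT_{p,p_k}A_k\in K_{p,t},\qquad
T_{t,q}=\lim_kB_kT_{q_k,q}\in K_{t,q}
\]
for all such $p$ and $q$. Separate continuity gives $T_{p',p}T_{p,t}=T_{p',t}$
and $T_{t,q}T_{q,q'}=T_{t,q'}$ for $p'<p$ and $q<q'$ in $F_\infty$.

The second limit is in fact strong. Let $g\in H_q$ and
$b\in F_\infty\cap(t,q]$. For large $k$, both $B_kT_{q_k,b}$ and $T_{t,b}$ lie
in $K_{t,b}$. Applying these two operators to $T_{b,q}g$, we find that
\[
\limsup_k\,\bigl|\,\|B_kT_{q_k,q}g\|-\|T_{t,q}g\|\,\bigr|
\le\osc_{t,b}(T_{b,q}g).
\]
By \eqref{thin} the norms converge, so $B_kT_{q_k,q}g\to T_{t,q}g$ in norm. We
may therefore pass to the limit in both factors of \eqref{prod}, and we obtain
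$T_{p,t}T_{t,q}=T_{p,q}$. Thus $T$ extends to a chain on $F_\infty\cup\{t\}$.

\smallskip
\emph{Step 3: Insertion of all times.}
Carry out Step 2 separately for each $t\notin F_\infty$. If $s<t$ both lie
outside $F_\infty$, put $T_{s,t}=T_{s,q}T_{q,t}\in K_{s,t}$, where
$q\in F_\infty\cap(s,t)$. Two choices $q<q'$ give the same operator
$T_{s,q}T_{q,q'}T_{q',t}$. The identity $T_{s,t}=T_{s,q}T_{q,t}$ now holds
whenever $s<q<t$ and $q\in F_\infty$. Given arbitrary $s<t<u$, choose
$p,q\in F_\infty$ with $s<p<t<q<u$. Then
\[
T_{s,t}T_{t,u}=T_{s,p}T_{p,t}T_{t,q}T_{q,u}=T_{s,p}T_{p,q}T_{q,u}=T_{s,u}.
\qedhere
\]
\end{proof}

\section{Concatenation and Markov measures}\label{S5}

Fix a continuous updating function $\Phi$ and probability measures
$(\mu_t)_{t\ge0}$ on $\sE$. From now on, $Y$ and $Z$ denote the canonical
processes $Y(e,x)=x$ and $Z(e,x)=\Phi(e,x)$ on $\Omega=\sE\times\W$. Put
\[
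\sF_t=\sigma(Z_0,Y^t),\qquad \sG_t=\sigma\bigl(Z_t,\Delta(Y,t)\bigr).
\]
By \eqref{upd}, $Z_s$ is $\sF_t$-measurable for $s\le t$ and $\sG_t$-measurable
for $s\ge t$. Let $\sM$ be the set of probability measures on $\Omega$ under
which $Z_t$ has law $\mu_t$ for each $t\ge0$ and $Y_t=Y_{t-}$ almost surely for
each $t>0$. We give $\sM$ the topology of weak convergence. A measure $P\in\sM$
is \emph{Markov} if $\E^P[V\mid\sF_t]=\E^P[V\mid Z_t]$ for every $t$ and every
bounded $\sG_t$-measurable $V$.

\begin{lemma}\label{Lcont}
If $t=0$, or if $x$ is continuous at $t$, then the map $(Y_t,Z_t)$ on $\Omega$
is continuous at $(e,x)$.
\end{lemma}

\begin{proof}
Only the case $\W=D^d_0$ and $t>0$ needs an argument, and it suffices to show
that $z=\Phi(e,x)$ is continuous at $t$. Let $s_n\uparrow t$ with $s_n<t$.
Since $x$ is continuous at $t$, the time changes $v\mapsto v+(v\wedge(t-s_n))$
show that $\Delta(x,s_n)\to\Delta(x,t)$ in $D^d_0$. Therefore
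\[
z(s_n+\cdot)=\Phi\bigl(z(s_n),\Delta(x,s_n)\bigr)\to
\Phi\bigl(z(t-),\Delta(x,t)\bigr)\quad\text{in }D^\sE.
\]
If $w_n\to w$ in $D^\sE$ and $v_n\to0$, then $w_n(v_n)\to w(0)$. With
$v_n=t-s_n$ this gives $z(t)=z(t-)$.
\end{proof}

We use a special case of the two-fold concatenation of
\cite[Corollary 4.7]{BS}. Let $P,Q\in\sM$ and $r\ge0$, and let $Q_r(z,\cdot)$
be a regular conditional law of $\Delta(Y,r)$ given $Z_r=z$ under $Q$. Draw
$(e,x)$ from $P$ and then $y$ from $Q_r(\Phi_r(e,x),\cdot)$. The law of
$(e,x^r+y((\cdot-r)^+))$ is denoted by $P\otimes_rQ$. Since $Z_r$ has law
$\mu_r$ under both $P$ and $Q$, this measure is well defined, agrees with $P$
on $\sF_r$ and agrees with $Q$ on $\sG_r$. In particular, it belongs to $\sM$.
By construction, for every $\sG_r$-measurable and $Q$-integrable $V$,
\begin{equation}\label{concat}
\E^{P\otimes_rQ}[V\mid\sF_r]=v(Z_r),\qquad\text{where }
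v(z)=\E^Q[V\mid Z_r=z].
\end{equation}
A set $\sK\subset\sM$ is \emph{stable} if $P\otimes_rQ\in\sK$ whenever
$P,Q\in\sK$ and $r\ge0$.

\begin{proposition}\label{PMarkov}
Every nonempty, compact and stable set $\sK\subset\sM$ contains a Markov
measure.
\end{proposition}

\begin{proof}
The increments of $Y$ need not be functions of the path of $Z$, so we record
them with a Fourier variable. For $P\in\sK$, $s<t$ and $\xi\in\mathbb Q^d$,
define a contraction between the complex spaces $L^2(\mu_t)$ and $L^2(\mu_s)$
by
\[
(A^{P,\xi}_{s,t}f)(z)=\E^P\bigl[e^{i\xi\cdot(Y_t-Y_s)}f(Z_t)\bigm|Z_s=z\bigr].
\]
It maps bounded functions to bounded functions. Let
$H_t=\bigoplus_{\xi\in\mathbb Q^d}L^2(\mu_t)$ and
$A^P_{s,t}=\bigoplus_\xi A^{P,\xi}_{s,t}$. For bounded continuous $f$ and $g$,
Lemma \ref{Lcont} shows that $\langle A^{P,\xi}_{s,t}f,g\rangle$ is continuous
in $P$. Such functions are dense in $L^2$, so $P\mapsto A^P_{s,t}$ is weakly
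continuous, and $K_{s,t}=\{A^P_{s,t}:P\in\sK\}$ is compact. By \eqref{concat},
\[
A^P_{s,t}A^Q_{t,u}=A^{P\otimes_tQ}_{s,u},\qquad s<t<u.
\]
Thus $(K_{s,t})$ is a system. Let $T_{s,t}=\bigoplus_\xi T^\xi_{s,t}$ be a
chain on $[0,\infty)$, as provided by Theorem \ref{Tsel}.

For $\pi=\{0=t_0<\dots<t_n\}$, let $\sK_\pi$ be the set of $P\in\sK$ such that
\begin{multline}\label{fdd}
\E^P\Bigl[f_0(Z_0)\prod_{j=1}^ne^{i\xi_j\cdot(Y_{t_j}-Y_{t_{j-1}})}
f_j(Z_{t_j})\Bigr]\\
=\int f_0\,T^{\xi_1}_{t_0,t_1}\Bigl(f_1\,T^{\xi_2}_{t_1,t_2}\bigl(f_2\cdots
T^{\xi_n}_{t_{n-1},t_n}f_n\bigr)\Bigr)\,d\mu_0
\end{multline}
for all $\xi_j\in\mathbb Q^d$ and all bounded measurable $f_j$. When the other
functions are fixed, both sides are continuous in $f_j$ for the norm of
$L^2(\mu_{t_j})$. So it is enough to require \eqref{fdd} for bounded continuous
$f_j$, and $\sK_\pi$ is closed.

To see that $\sK_\pi$ is nonempty, choose $P_j\in\sK$ with
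$A^{P_j}_{t_{j-1},t_j}=T_{t_{j-1},t_j}$, and put $R_1=P_1$ and
$R_{j+1}=R_j\otimes_{t_j}P_{j+1}$. Conditioning on $\sF_{t_{n-1}}$ by means of
\eqref{concat} and using induction on $n$, we get $R_n\in\sK_\pi$.

Moreover, $\sK_\pi$ shrinks as $\pi$ grows. Indeed, a point $t_j$ with $0<j<n$
is removed from \eqref{fdd} by taking $f_j=1$ and $\xi_j=\xi_{j+1}$, because
$T$ is a chain. The point $t_n$ is removed by taking $f_n=1$ and $\xi_n=0$. By
compactness, some $P$ belongs to every $\sK_\pi$.

Fix $t\ge0$, and consider a partition with $t_k=t$. Write the random variable
in \eqref{fdd} as $UV$, where $V$ is the product of the factors with $j>k$. Let
\[
v=T^{\xi_{k+1}}_{t_k,t_{k+1}}\bigl(f_{k+1}\cdots
T^{\xi_n}_{t_{n-1},t_n}f_n\bigr).
\]
Comparing \eqref{fdd} with the same identity for $\{t_0,\dots,t_k\}$, in which
$f_k$ is replaced by $f_kv$, we find that $\E^P[UV]=\E^P[Uv(Z_t)]$. The
variables $U$ form a class that is closed under products and conjugation and
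generates $\sF_t$. The monotone class theorem gives $\E^P[V\mid\sF_t]=v(Z_t)$.
The variables $f(Z_t)V$, with $f$ bounded and measurable, form a class of the
same kind that generates $\sG_t$. A second application of the monotone class
theorem shows that $P$ is Markov.
\end{proof}

\section{Closure and tightness}\label{S6}

We keep the notation of Section \ref{S5}. A measurable function $\psi$ on
$[0,\infty)\times\sE$ is called \emph{$\mu$-integrable} if
$\int_0^t\int|\psi(s,z)|\,\mu_s(dz)\,ds<\infty$ for all $t$. Since the
marginals are fixed, estimates for such a function are uniform over $\sM$. This
observation is used in the same way in Corollary 4.13 and Proposition 6.1 of
\cite{BS}.

\begin{lemma}\label{Lclosed}
Let $\xi\in\R^d$, let $\varphi$ be bounded and continuous on $\sE$, and let
$\psi$ be $\mu$-integrable. The set of $P\in\sM$ under which
\begin{equation}\label{mart}
e^{i\xi\cdot Y_t}\varphi(Z_t)-\int_0^te^{i\xi\cdot Y_v}\psi(v,Z_v)\,dv
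\end{equation}
is an $\{\sF_t\}$-martingale is stable and is closed in $\sM$.
\end{lemma}

\begin{proof}
The martingale property says that $\E^P[UN_{s,t}]=0$ for all $s<t$ and all
bounded $\sF_s$-measurable $U$, where
\[
N_{s,t}=e^{i\xi\cdot(Y_t-Y_s)}\varphi(Z_t)-\varphi(Z_s)
-\int_s^te^{i\xi\cdot(Y_v-Y_s)}\psi(v,Z_v)\,dv.
\]
It suffices to let $U$ be a bounded continuous function of $Z_0$ and finitely
many $Y_v$ with $v\le s$. If $\psi$ is bounded and continuous, then
$P\mapsto\E^P[UN_{s,t}]$ is continuous on $\sM$, by Lemma \ref{Lcont} and
bounded convergence. In general, approximate $\psi$ by bounded continuous
functions in $L^1(\mu_v(dz)\,dv)$ on $[0,t]\times\sE$. The corresponding
expectations converge uniformly in $P\in\sM$, so the map is again continuous.
This proves that the set is closed.

Let $P$ and $Q$ belong to the set, and put $R=P\otimes_rQ$. The martingale
property holds under $R$ on $[0,r]$, since $R=P$ on $\sF_r$. For $r\le s<t$ it
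suffices to consider $U=U_1U_2$, where $U_1$ is bounded and $\sF_r$-measurable
and $U_2$ is a bounded function of $(Y_v-Y_r)_{r\le v\le s}$. The variable
$U_2N_{s,t}$ is $\sG_r$-measurable, and $\E^Q[U_2N_{s,t}\mid Z_r]=0$. By
\eqref{concat}, $\E^R[UN_{s,t}]=0$. The case $s<r<t$ follows from the tower
property.
\end{proof}

\begin{lemma}\label{Ltight}
Let $\sK\subset\sM$, and let $X$ be a c\`adl\`ag $\R^d$-valued process on
$\Omega$ with $X_0=0$. Suppose that under every $P\in\sK$ it is a
semimartingale with the same differential characteristics
$(\beta,\gamma,\kappa)(t,Z_t)$, and that $\ell=\ell(\beta,\gamma,\kappa)$ is
$\mu$-integrable. Then the laws of $X$ under $P\in\sK$ are tight in $D_0^d$,
and no weak limit of these laws has a fixed time of discontinuity.
\end{lemma}

\begin{proof}
For $N,\delta>0$ put
\[
\rho_N(\delta)=\inf_{m\ge0}\Bigl(m\delta+\int_0^N\!\!\int(\ell(v,z)-m)^+
\,\mu_v(dz)\,dv\Bigr).
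\]
Then $\rho_N(\delta)\to0$ as $\delta\to0$. For stopping times
$\tau\le\tau'\le(\tau+\delta)\wedge N$ and $P\in\sK$, we have
$\E^P\int_\tau^{\tau'}\ell(v,Z_v)\,dv\le\rho_N(\delta)$.

Write $X=B+M+J$, where $B=\int\beta(v,Z_v)\,dv$, $J$ is the sum of the jumps of
size greater than one, and $M$ is a locally square-integrable martingale. The
variation of $B$, the trace of $\langle M\rangle$ and the compensator of the
number of jumps of $J$ all have densities bounded by $\ell(v,Z_v)$. The Markov
and Doob inequalities give
\begin{equation}\label{Aldous}
P\Bigl[\sup_{\tau\le v\le\tau'}|X_v-X_\tau|>2\eta\Bigr]
\le(1+\eta^{-1}+\eta^{-2})\rho_N(\delta),\qquad\eta>0.
\end{equation}
They also show that $\sup_{v\le N}|B_v+M_v|$ and the number of jumps of $J$ on
$[0,N]$ are bounded in probability, uniformly in $P$. The probability of a jump
larger than $a$ on $[0,N]$ is at most
$\int_0^N\int\kappa(v,z,\{|y|>a\})\,\mu_v(dz)\,dv$, which tends to zero as
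$a\to\infty$. So $\sup_{v\le N}|X_v|$ is bounded in probability, uniformly in
$P$. This and \eqref{Aldous} are the two hypotheses of Aldous's tightness
criterion \cite[Theorem VI.4.5]{JS}.

Finally, let $0<\delta<t$. The set of paths with a jump larger than $4\eta$ in
$(t-\delta,t+\delta)$ is open in $D^d_0$. By \eqref{Aldous}, its measure under
any limit law is at most $(1+\eta^{-1}+\eta^{-2})\rho_{2t}(2\delta)$. Letting
$\delta\to0$ and then $\eta\to0$, we see that a jump at $t$ has probability
zero.
\end{proof}

Since $C^d_0$ is a closed subspace of $D^d_0$, the lemma gives tightness in
$C^d_0$ when $X$ is continuous.

\section{Proofs of the main results}\label{S7}

Theorems \ref{Tmain} and \ref{Tjump} both follow from a statement that involves
only the mimicking equation and the marginals.

\begin{theorem}\label{Tgen}
Let $\Phi\colon\sE\times\W\to\W^\sE$ be a continuous updating function, and let
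$(\wh b,\wh c,\wh\kappa)$ be a measurable triplet on $[0,\infty)\times\sE$.
Suppose that some filtered probability space carries adapted processes $Y'$,
with paths in $\W$, and $Z'=\Phi(Z'_0,Y')$ such that $Y'$ is a semimartingale
with differential characteristics $(\wh b,\wh c,\wh\kappa)(t,Z'_t)$. Let
$\mu_t$ be the law of $Z'_t$, and assume that $\ell(\wh b,\wh c,\wh\kappa)$ is
$\mu$-integrable. Then there is a Markov measure $P\in\sM$ under which $Y$ is a
semimartingale with differential characteristics
$(\wh b,\wh c,\wh\kappa)(t,Z_t)$.
\end{theorem}

\begin{proof}
\emph{Step 1: The set of solutions.}
For $\xi\in\R^d$ put
\[
\psi_\xi(t,z)=i\xi\cdot\wh b(t,z)-\tfrac12\xi\cdot\wh c(t,z)\xi
+\int\bigl(e^{i\xi\cdot y}-1-i\xi\cdot h(y)\bigr)\,\wh\kappa(t,z,dy).
\]
This function is bounded by a constant multiple of
$\ell(\wh b,\wh c,\wh\kappa)$, so it is $\mu$-integrable. Let $M^\xi$ be the
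process \eqref{mart} with $\varphi=1$ and $\psi=\psi_\xi$. Let $\sK$ be the set
of $P\in\sM$ under which every $M^\xi$ is an $\{\sF_t\}$-martingale.

By \cite[Theorem II.2.42]{JS}, $Y$ is a semimartingale with the stated
characteristics if and only if every $M^\xi$ is a local martingale. Under
$P\in\sM$, the process $M^\xi$ is almost surely c\`adl\`ag and
$\sup_{s\le t}|M^\xi_s|$ is integrable. Hence it is a local martingale for the
usual augmentation if and only if it is an $\{\sF_t\}$-martingale. So $\sK$
consists of those $P\in\sM$ under which $Y$ has the stated characteristics. The
same criterion, applied to $Y'$, shows that the $M^\xi$ are martingales under
the law of $(Z'_0,Y')$. This law belongs to $\sM$, because a semimartingale with
absolutely continuous characteristics has no fixed time of discontinuity. Thus
$\sK$ is nonempty.

\smallskip
\emph{Step 2: Compactness.}
The law of $Z_0$ is fixed, so Lemma \ref{Ltight} shows that $\sK$ is tight. Let
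$P_n\in\sK$ converge weakly to $P$. By the same lemma, $Y$ has no fixed time of
discontinuity under $P$. By Lemma \ref{Lcont}, $Z_t$ then has law $\mu_t$ under
$P$ for every $t$. So $P\in\sM$, and Lemma \ref{Lclosed} gives $P\in\sK$.

\smallskip
\emph{Step 3: Selection.}
The set $\sK$ is stable by Lemma \ref{Lclosed}. Proposition \ref{PMarkov}
provides a Markov measure in $\sK$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Tmain} and \ref{Tjump}]
Let $\mu_t$ be the marginals of the process to be mimicked. The conditional
Jensen inequality shows that $\ell(\wh b,\wh c,\wh\kappa)$ is $\mu$-integrable.
Here $\wh c=\wh\sigma\wh\sigma^{tr}$ and $\wh\kappa=0$ in the case of Theorem
\ref{Tmain}. The triplet is determined $\mu_t(dz)\,dt$-almost everywhere, so
the choice of version is immaterial. Processes $Y'$ and $Z'$ as in Theorem
\ref{Tgen}, with these marginals, exist by \cite[Theorem 3.6]{BS} in the
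continuous case and by the main theorem of \cite{LL} in the c\`adl\`ag case.
Let $P$ be the measure given by Theorem \ref{Tgen}. The canonical processes on
$(\Omega,\{\sF_t\},P)$ satisfy the conclusions of Theorem \ref{Tjump}.

For Theorem \ref{Tmain} it remains to construct $\wh W$. Take the product of
$(\Omega,P)$ with a space carrying a $d$-dimensional Brownian motion $W'$. Write
$\wh Y$ and $\wh Z$ for $Y$ and $Z$ on the product, and let $\wh\sF_t$ be
generated by $\sF_t$, by $(W'_s)_{s\le t}$ and by the null sets. Since $W'$ is
independent of $(\wh Y,\wh Z)$, \eqref{Markov} holds for this filtration. Let
$M=\wh Y-\int\wh b(s,\wh Z_s)\,ds$ and $\Sigma_s=\wh\sigma(s,\wh Z_s)$, and let
$\Sigma^+_s$ be the Moore--Penrose inverse of $\Sigma_s$. Define
\[
\wh W_t=\int_0^t\Sigma_s^+\,dM_s+\int_0^t(I-\Sigma_s^+\Sigma_s)\,dW'_s.
\]
We have $d\langle M\rangle_s=\Sigma_s\Sigma_s^{tr}\,ds$, and
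$\Sigma_s^+\Sigma_s$ is an orthogonal projection. By L\'evy's theorem, $\wh W$
is a Brownian motion for $\{\wh\sF_{t+}\}$. It is continuous and starts at
zero, so it is adapted to $\{\wh\sF_t\}$ and is a Brownian motion for that
filtration too. Finally, $M-\int\Sigma\,d\wh W=\int(I-\Sigma\Sigma^+)\,dM$ has
zero quadratic variation. This gives (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tsup}]
For $t>1$ set $b=0$, $c=0$ and $\mu_t=\mu_1$. Take $\sE=\R^d$, $\W=C^d_0$ and
$\Phi(e,x)=e+x$. In this case $\sM$ is weakly closed. Let $\sK$ be the set of
$P\in\sM$ under which $f(Z_t)-\int_0^tL_sf(Z_s)\,ds$ is a martingale for every
$f\in C_c^\infty(\R^d)$. It is nonempty by \cite[Theorem 1.1]{BRS}. It is
closed and stable by Lemma \ref{Lclosed} with $\xi=0$. By Proposition
\ref{PMarkov}, we need only prove tightness.

Let $V(z)=\log(1+|z|^2)$. By \eqref{BRS},
$C=\int_0^\infty\int|L_tV|\,d\mu_t\,dt$ is finite. Let $0<r<R$ and
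$\tau_R=\inf\{t:|Z_t|\ge R\}$. Apply optional stopping, on the event
$\{|Z_0|\le r\}$, to a test function that agrees with $V$ on a neighborhood of
$\{|z|\le R\}$. This gives
\[
\sup_{P\in\sK}P[\tau_R<\infty]\le\mu_0(\{|z|>r\})
+\frac{\log(1+r^2)+C}{\log(1+R^2)}.
\]
Hence the left side tends to zero as $R\to\infty$.

Now choose $f\in C_c^\infty(\R^d;\R^d)$ with $f(z)=z$ for $|z|\le R$. Apply the
martingale property to the components of $f$ and to their products. It shows
that $f(Z)$ is a continuous semimartingale with drift $L_tf(Z_t)$ and
covariance $(Df\,c\,Df^{tr})(t,Z_t)$. Both functions are $\mu$-integrable, so
the laws of $f(Z)$ under $P\in\sK$ are tight by Lemma \ref{Ltight}. Since
$f(Z)=Z$ on $\{\tau_R=\infty\}$, the set $\sK$ is tight.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TKel}]
For $s<t$ consider the couplings $\pi(dx,dy)=\mu_s(dx)\,k(x,dy)$ of $\mu_s$ and
$\mu_t$ such that $\int y\,k(x,dy)=x$ for $\mu_s$-almost every $x$. By
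Strassen's theorem \cite[Theorem 8]{St}, such a coupling exists because $\mu_s$
and $\mu_t$ are in convex order. These couplings form a weakly compact set.
Indeed, they are characterized among all couplings by
$\int g(x)(y-x)\,d\pi=0$ for bounded continuous $g$, and $|y-x|$ is uniformly
integrable when the marginals are fixed.

Let $H_t=L^2(\mu_t)$, and let $K_{s,t}$ be the set of the corresponding
contractions $f\mapsto\int f(y)\,k(\cdot,dy)$. The operator determines the
coupling and depends continuously on it, so $K_{s,t}$ is compact. A composition
of martingale kernels is a martingale kernel, so $(K_{s,t})$ is a system.
Theorem \ref{Tsel} gives martingale kernels $k_{s,t}$ such that
$\mu_sk_{s,t}=\mu_t$ and, for all $s<t<u$, $k_{s,t}k_{t,u}=k_{s,u}$ holds
$\mu_s$-almost everywhere. The measures
\[
\mu_{t_0}(dx_0)\,k_{t_0,t_1}(x_0,dx_1)\cdots k_{t_{n-1},t_n}(x_{n-1},dx_n)
\]
are therefore consistent. Kolmogorov's extension theorem yields a Markov
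process $X$ with marginals $\mu_t$, and
$\E[X_t\mid X_v,\,v\le s]=\int y\,k_{s,t}(X_s,dy)=X_s$ for $s<t$.

Suppose that $t\mapsto\mu_t$ is weakly right-continuous. By martingale
regularization, the right limits $X_{t+}$ along the rationals exist almost
surely and in $L^1$, and they form a c\`adl\`ag process. The variable $X_{t+}$
has law $\mu_t$, and $\E[X_{t+}\mid X_t]=X_t$. Equality thus holds in the
conditional Jensen inequality for the strictly convex function
$(1+|x|^2)^{1/2}$, so $X_{t+}=X_t$ almost surely. Hence $(X_{t+})_{t\ge0}$ is a
c\`adl\`ag modification of $X$, and it is again a Markov martingale.
\end{proof}

\end{document}
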